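\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\vol}{\mathrm{vol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{The Higher-Genus B-Model and the Conifold Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The higher-genus amplitudes of the B-model are expected to satisfy the holomorphic anomaly equations and to have the conifold gap. With more than one parameter these requirements are overdetermined. We prove that they can be met in every genus in two settings. For a Landau--Ginzburg model $(\C^4,f)$ of central charge less than two, that is, for any quasi-homogeneous canonical isolated hypersurface singularity of dimension three, they have exactly one solution. This constructs the all-genus B-model of every such singularity, with no holomorphic ambiguity. On the full moduli space of quintic threefolds, solutions exist in all genera, and the ambiguity in genus $g$ is exactly the space of $SL_5$-invariant polynomials of degree $2g-2$. It vanishes in genus two and three. The proof quantizes the period map near nodes and cusps and then solves a Cousin problem.
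\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Bershadsky--Cecotti--Ooguri--Vafa \cite{BCOV} attached to a Calabi--Yau (CY) threefold a sequence of amplitudes $F_g$, linked by the holomorphic anomaly equations. The amplitude $F_1$ is an analytic torsion. It was developed by Fang--Lu--Yoshikawa \cite{FLY} and Eriksson--Freixas i Montplet--Mourougane \cite{EFM}, and Fan--Fang \cite{FF} introduced its Landau--Ginzburg (LG) counterpart. Tang--Yan \cite{TY} recently proved that the two agree, up to a constant, for hypersurfaces in projective space. Their argument rests on an anomaly formula, on the behavior at a single node, and on the simple global shape of the parameter space. This paper determines what these three ingredients give in higher genus.

Witten \cite{Wit} interpreted the anomaly equations as saying that $\exp\sum\hbar^{g-1}F_g$ is a wave function on $H^3$; see also Aganagic--Bouchard--Klemm \cite{ABK} and Coates--Iritani \cite{CI}. The equations determine $F_g$ from lower genera up to a holomorphic function on the moduli space. Fixing this \emph{holomorphic ambiguity} is the central difficulty of the subject. The main tool is a boundary condition at a node. Ghoshal--Vafa \cite{GV} predicted the leading pole there. Huang--Klemm \cite{HK} and Huang--Klemm--Quackenbush \cite{HKQ} found that all subleading poles are absent:
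\[
F_g=\frac{\mathrm B_{2g}}{2g(2g-2)}\,t^{2-2g}+\text{holomorphic},
\]
where $t$ is the vanishing period and $\mathrm B_{2g}$ is the Bernoulli number. This is the \emph{conifold gap}. Haghighat--Klemm--Rauch \cite{HKR} argued from examples that for noncompact threefolds it removes the ambiguity in positive degree altogether.

With one parameter, the gap is a condition at finitely many points and can always be imposed. With several, it prescribes a polar part along a singular hypersurface, and it is unclear whether any solution exists. Costello--Li \cite{CL} set up the quantum theory on a compact CY manifold and Li--Wang \cite{LW} announced an explicit quantization, but to our knowledge the gap has not been proved for their amplitudes. When the threefold is governed by a spectral curve, the recursion of Eynard--Orantin \cite{EO} solves the anomaly equations \cite{EMO}. The closest earlier result we know is due to Iorgov--Iwaki--Lisovyy--Zhuravlov \cite{IILZ}, who proved the gap for the Weierstrass curve, and hence existence for the $A_2$ singularity. Neither the quintic nor a general threefold singularity comes with a spectral curve.

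We show that the $A_2$ singularity carries the only obstruction.

\paragraph{Main Theorem.}
\emph{For every quasi-homogeneous canonical isolated hypersurface singularity of dimension three, the anomaly equations with the conifold gap have a unique homogeneous solution in all genera. For the complete family of quintic threefolds they have homogeneous solutions in all genera. Given the lower genera, the possible $F_g$ form an affine space over the $SL_5$-invariant polynomials of degree $2g-2$.}

\begin{remark}
The singularities in question define the four-dimensional superconformal theories of Shapere--Vafa \cite{SV} and Xie--Yau \cite{XY}. Examples are $z_1^2+z_2^3+z_3^5+z_4^7$ and $z_1^3+z_2^3+z_3^3+z_4^3$. Our amplitudes are those of the noncompact CY threefolds that smooth the singularity. They are different from the Saito--Givental potentials of $f$.
\end{remark}

\begin{remark}
We characterize the amplitudes by their equations, and we do not identify them with those of \cite{LW}. For the quintic we do not single out one solution beyond genus three. The theorem shows that the gap cannot do so in all genera, since powers of the discriminant are invariants.
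\end{remark}

\noindent The proof has a local and a global step.
\begin{itemize}
\item Outside a subset of codimension three, a singular fiber has one node, two nodes or one cusp. Near such a fiber we write the period map as a holomorphic Lagrangian immersion followed by a universal symplectic transformation. Quantizing that transformation produces all local solutions.
\item The local solutions in genus $g$ form a torsor under holomorphic functions. It is trivial because removing a subset of codimension three from $\C^m$ creates no first cohomology. Weights then determine the ambiguity.
\end{itemize}

As an application we obtain a higher-genus form of the B-model CY/LG correspondence. Define a B-model of the orbifold $(\C^5/\Z_5,f)$ by Definition~\ref{def:model} below, with the periods replaced by the integrals $\frac1{2\pi i}\int e^{-f}dz$ over $\Z_5$-invariant cycles.

\begin{corollary}\label{cor:cylg}
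The orbifold $(\C^5/\Z_5,f)$ has a B-model in all genera. Any such model and any B-model of the quintic agree in genus two and three. In the first genus $g$ where they differ, the difference is an invariant polynomial of degree $2g-2$ in $f$.
\end{corollary}

\subsection{The settings}

\subsubsection{Two families of threefolds}

\paragraph{The LG family.}
Let $f\in\C[z_1,\dots,z_4]$ be quasi-homogeneous of weight one with an isolated critical point, where $z_j$ has weight $q_j\in(0,\frac12]$. We assume
\[
\theta:=q_1+q_2+q_3+q_4-1>0 .
\]
Equivalently, the central charge $2-2\theta$ is less than two, or the singularity is canonical. We exclude the quadric, for which the gap is the whole answer. After completing squares, the variables of weight $\frac12$ enter $f$ only through a nondegenerate quadratic form.

Choose monomials $\phi_1=1,\phi_2,\dots,\phi_\mu$, ordered by weight, that form a basis of the Jacobian ring. The spectral numbers $\alpha_i=\operatorname{wt}\phi_i+\theta+1$ lie in $(1,3)$ and are symmetric about $2$. Put
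\[
f_u=f+\sum_iu_i\phi_i,\qquad \operatorname{wt}u_i=2+\theta-\alpha_i .
\]
Let $M\subset\C^\mu$ be the coordinate subspace of the $u_i$ of positive weight. For $b\in M$ set
\[
X_b=\{f_b=0\}\subset\C^4,\qquad \Omega_b=\Res(dz/f_b).
\]
Let $r$ be the number of $\alpha_i<2$. We call $u_1,\dots,u_r$ the \emph{moduli}, and write $\tau$ for the other coordinates of $M$, the masses and couplings. Set $\vol=du_1\wedge\dots\wedge du_r$.

\paragraph{The CY family.}
Let $M\cong\C^{126}$ be the space of quintic forms in five variables. For $f\in M$ set
\[
X_f=\{f=0\}\subset\mathbb P^4,\qquad\Omega_f=\Res(\vartheta/f),
\]
where $\vartheta$ is the contraction of $dz$ with the Euler field of $\C^5$. Here $r=102$, there are no parameters $\tau$, and we put $\theta=-1$. Let $\vol$ be the $r$-form obtained by contracting the standard volume form of $M$ with a basis of $\mathfrak{sl}_5$.

\medskip
In both cases let $D=\{\Disc=0\}$ be the reduced discriminant and $M^\circ=M\setminus D$. Over $M^\circ$ the groups $H_3(X_b,\C)$ form a local system with a skew intersection form $\langle\ ,\ \rangle$. Its radical $K$ is zero in the CY case. The periods $\Pi_\gamma=\int_\gamma\Omega_b$ have weight $\theta$, and in the CY case they are $SL_5$-invariant.

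\subsubsection{The anomaly equations and the gap}

A \emph{frame} is a locally constant system of cycles $A_1,B_1,\dots,A_r,B_r$ with $\langle A_i,B_j\rangle=\delta_{ij}$ and $\langle A_i,A_j\rangle=\langle B_i,B_j\rangle=0$. Put
\[
x_i=\Pi_{A_i},\qquad p_i=2\pi i\,\Pi_{B_i}.
\]
The frame is \emph{admissible} where $dx=dx_1\wedge\dots\wedge dx_r$ is nonzero at fixed $\tau$. By Proposition~\ref{prop:lag}, admissible frames exist near every point of $M^\circ$, and at fixed $\tau$ the form $p\,dx=\sum p_i\,dx_i$ is closed. Define $F_0$ and $F_1$ by
\begin{equation}\label{eq:F1}
dF_0=p\,dx,\qquad F_1=-\frac12\log\frac{dx}{\vol}-\frac1{12}\log\Disc .
\end{equation}
A change of frame is an affine symplectic substitution $(x,p)\mapsto(x',p')$. It has a quadratic generating function $S(x',x,w)$ with auxiliary variables $w$, so that $dS=p'dx'-p\,dx$ on $\{\partial_wS=0\}$.

Suppose that $X_b$ has exactly one singular point, a node. Let $\delta$ be the vanishing cycle and $t=\Pi_\delta$. In a frame with $A_1=\delta$, all $x_i$ extend holomorphically to $b$. We call such a frame \emph{adapted} if it is admissible at $b$.

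\begin{definition}\label{def:model}
A \emph{B-model} assigns holomorphic functions $F_g(x,\tau)$, $g\geq2$, to every frame on its admissible locus in $M^\circ$, subject to three conditions.
\begin{enumerate}[({A}1)]
\item \emph{Anomaly equations.} For two admissible frames, the series $Z=\exp\sum_{g\ge0}\hbar^{g-1}F_g$ are related by the stationary phase expansion
\[
Z'(x')=\int e^{S(x',x,w)/\hbar}Z(x)\,dx\,dw .
\]
\item \emph{Gap.} In every adapted frame at a one-node point, the function $F_g-\frac{\mathrm B_{2g}}{2g(2g-2)}t^{2-2g}$ extends holomorphically to that point.
\item \emph{Homogeneity.} $F_g$ has weight $(2-2g)\theta$.
\end{enumerate}
\end{definition}

The functions \eqref{eq:F1} satisfy (A1) in genus zero and one. Condition (A1) is the wave function form of the anomaly equations \cite{Wit,ABK,CI}. The non-holomorphic amplitudes of \cite{BCOV} are recovered by passing to the complex conjugate polarization.

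\begin{theorem}\label{thm:LG}
The LG family has exactly one B-model.
\end{theorem}

\begin{theorem}\label{thm:CY}
For the CY family and $g\geq2$, every solution of {\rm(A1)--(A3)} up to genus $g-1$ extends to genus $g$. The extensions form an affine space over the $SL_5$-invariant polynomials of degree $2g-2$ on $M$. In particular B-models exist, and $F_2$ and $F_3$ are unique.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:cylg}]
Given $\gamma\in H_3(X_f)$, take the tube over $\gamma$ in $\mathbb P^4\setminus X_f$, its preimage in $\{f=1\}$, and the real cone $\Gamma$ over that preimage. These cones span the invariant cycles, and we transport the skew form to them. Integration in the radial variable gives $\int_\Gamma e^{-f}dz=2\pi i\,\Pi_\gamma$. So the two sets of conditions coincide, and Theorem~\ref{thm:CY} applies.
\end{proof}

\subsection{Conventions}

We use Picard--Lefschetz theory and the standard properties of periods of vanishing cycles as in \cite{AGV}. The sign of $\langle\ ,\ \rangle$ is chosen so that $\Pi_\gamma-\frac{\langle\delta,\gamma\rangle}{2\pi i}t\log t$ is single-valued at a node. A \emph{cusp} is a threefold singularity of type $A_2$. The function $F_0$ is defined up to a function of $\tau$, and $F_1$ up to a constant. These choices never affect genus two or higher. In genus one, the gap means that $F_1+\frac1{12}\log t$ is holomorphic.

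\subsection{Organization of the paper}

In \S\ref{sec:wave} we set up the calculus of wave functions and introduce the kernels of a node and of a cusp. In \S\ref{sec:periods} we study the period map near the discriminant. The theorems are proved in \S\ref{sec:proof}. Appendix~\ref{app} recalls why the Weierstrass curve has the gap.

\section{Wave functions and kernels}\label{sec:wave}

\subsection{The stationary phase calculus}

Let $\Phi=\sum_{g\geq0}\hbar^{g-1}\Phi_g(x,y)$, where $\Phi_0(x,\cdot)$ has a nondegenerate critical point $y(x)$. We write $\int e^\Phi dy=\exp\sum\hbar^{g-1}F_g(x)$ for the stationary phase expansion at this point, with the constant prefactor dropped. Then $F_0=\Phi_0(x,y(x))$, and for $g\geq1$
\begin{equation}\label{eq:tri}
F_g=\Phi_g(x,y(x))+\text{terms involving only }\Phi_0,\dots,\Phi_{g-1}.
\end{equation}
These formal integrals obey Fourier inversion, and they obey Fubini's theorem whenever the inner integral is nondegenerate.

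Let $L\to H$ be a Lagrangian immersion into an affine symplectic space, possibly depending on parameters $\tau$. Affine Darboux coordinates $(x,p)$ are admissible where $x$ restricts to coordinates on $L$. A \emph{state} on $L$ assigns a series $Z=\exp\sum\hbar^{g-1}F_g(x)$, with $dF_0=p\,dx$, to all admissible coordinates, subject to (A1). The transformation (A1) is independent of the generating function and is transitive \cite{ABK,CI}. A state can therefore be prescribed freely in one admissible coordinate system. By \eqref{eq:tri}, two states that agree below genus $g$ differ in genus $g$ by a function on $L$ that does not depend on the coordinates.

Let $\Psi$ be a local symplectic isomorphism from $H'$ to $H$. A \emph{kernel} for $\Psi$ is a state on its graph, with $dF_0=p\,dx-p'dx'$.

\begin{lemma}\label{lem:kernel}
A kernel $\cU$ for $\Psi$ sends each state $Z'$ on $L'$ to a state $\cU Z'$ on $\Psi(L')$. Adding a function $h$ to the genus $g$ term of $Z'$ adds $h$ to the genus $g$ term of $\cU Z'$ and leaves the lower terms unchanged. Kernels compose, and $(\cU_1\cU_2)Z'=\cU_1(\cU_2Z')$.
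\end{lemma}

\begin{proof}
At a given point, generic Darboux coordinates on $H$ and $H'$ are admissible for $L'$, for $\Psi(L')$ and for the graph. In such coordinates put
\[
(\cU Z')(x)=\int\cU(x,x')Z'(x')\,dx'.
\]
The critical locus of the phase is the fiber product of the graph with $L'$. This fiber product is transverse and isomorphic to $L'$. The critical point is nondegenerate because $x$ restricts to coordinates on $\Psi(L')$.

A change of coordinates on $H$ acts on $\cU$ by (A1), and by Fubini it acts on $\cU Z'$ in the same way. A change of coordinates on $H'$ transforms $\cU$ and $Z'$ by mutually inverse Gaussian integrals, which cancel by Fubini and Fourier inversion. So $\cU Z'$ is a well-defined state. The second assertion is \eqref{eq:tri}. Composition is defined by the same integral, and associativity is again Fubini.
\end{proof}

The identity has the kernel $e^{x\cdot p'/\hbar}$ in the coordinates $(x,p')$. Multiplying by it extends a kernel $\cU$ on one factor of a product to a kernel $\cU\otimes1$ on the product.

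\subsection{The kernel of a node}

Define $G(t)$ by
\[
\log G(t)=\frac1\hbar\Big(\frac{t^2}2\log t-\frac{t^2}4\Big)-\frac1{12}\log t+\sum_{g\geq2}\frac{\mathrm B_{2g}}{2g(2g-2)}\hbar^{g-1}t^{2-2g}.
\]
Let $\delta\notin K$ be a cycle and $t=\Pi_\delta$. In a frame with $A_1=\delta$, let $\Psi_\delta$ be the symplectic map $p_1\mapsto p_1+t\log t$ that fixes the other coordinates. Let $\cG_\delta$ be its kernel $G(t)e^{x\cdot p'/\hbar}$. It has the following properties.
\begin{enumerate}[(i)]
\item In any admissible frame with $A_1=\delta$, it acts as multiplication by $G(t)$. Indeed, two frames with the same $A_1$ are related by an integral in which $x_1$ is only a parameter.
\item If $\langle\delta_1,\delta_2\rangle=0$, then $\cG_{\delta_1}$ and $\cG_{\delta_2}$ commute. Indeed, there is a frame in which both $t_1$ and $t_2$ are affine functions of $x$, and there both products have the kernel $G(t_1)G(t_2)e^{x\cdot p'/\hbar}$.
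\item It is compatible with monodromy. Continuation around $t=0$ multiplies $G$ by a constant and by $e^{\pi it^2/\hbar}$, which is the effect of the change of frame $B_1\mapsto B_1+A_1$.
\end{enumerate}

\subsection{The kernel of a cusp}

For $a=(a_2,a_3)\in\C^2$ let $E_a$ be the curve $w^2=4v^3-a_2v-a_3$, and let $\Delta=a_2^3-27a_3^2$. For $j=0,1$ put
\[
\varpi_j(a)=\frac1{2\pi i}\,[v^jw\,dv]\in H^1(E_a,\C).
\]
Frames and coordinates $(x,p)$ are defined from $\varpi_0$ as before, with modulus $a_3$ and parameter $a_2$. We use the following known result.

\begin{proposition}[\cite{EO,EMO,IILZ}]\label{prop:W}
For $g\geq2$ let $F_g$ be the Eynard--Orantin free energy of the spectral curve $(E_a,v,w)$, with the bidifferential normalized on the $A$-cycle. Let $F_1=-\frac12\log(\partial x/\partial a_3)-\frac1{12}\log\Delta$. At fixed $a_2$ these functions define a state over $\{\Delta\neq0\}$, and it has the gap at every point of $\{\Delta=0\}\setminus\{0\}$.
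\end{proposition}

The transformation law is from \cite{EO,EMO} and the gap is from \cite{IILZ}.

By Legendre's relation, $dp\wedge dx=c\,da_3\wedge da_2$ for a constant $c\neq0$. So $\varpi_0$ is a multivalued symplectic map out of $\C^2$ with Darboux coordinates $(x',p')=(a_2,ca_3)$. Fix the dependence of $F_0$ on $a_2$ by $dF_0=p\,dx-p'dx'$. Then the series $\exp\sum\hbar^{g-1}F_g(x,a_2)$ is a kernel for $\varpi_0$, which we call $\cK$. It is compatible with monodromy, because Proposition~\ref{prop:W} applies to all frames.

Consider a point $a\neq0$ with $\Delta=0$, and let $\delta$ be its vanishing cycle. There $(t,a_2)$ are coordinates, and the gap says that $\cK/G(t)$ is holomorphic in them. Hence
\begin{equation}\label{eq:factor}
\cK=\cG_\delta\,\cK',
\end{equation}
where $\cK'$ is a kernel for $\Psi_\delta^{-1}\circ\varpi_0$ that is holomorphic at $a$.

\section{Periods near the discriminant}\label{sec:periods}

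\subsection{The strata of codimension at most two}

Let $Y\subset M$ be the set where $X_b$ has total Milnor number at least three, or has a non-isolated singularity. Outside $Y$, the fiber $X_b$ is smooth or has one node, two nodes or one cusp.

\begin{lemma}\label{lem:codim}
The set $Y$ has codimension at least three. At every point outside $Y$, the family induces a versal deformation of the singularities of $X_b$.
\end{lemma}

\begin{proof}
We first show that $T_bM\to\cO_S$ is surjective for every subscheme $S$ of length at most three of the singular scheme of $X_b$. This is clear for quintics. In the LG case, $S$ lies in the subspace where the variables of weight $\frac12$ vanish. Polynomials of degree at most two in the other variables surject onto $\cO_S$, and they have weight less than one. Modulo the Jacobian ideal of $f_b$, they are therefore combinations of the $\phi_i$ of weight less than one. This proves the claim, and versality follows.

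Now consider a general point of a component of $Y$. Along that component, apply the splitting lemma with parameters at the singular points. The local equation becomes a nondegenerate quadratic form in variables $z'$ plus a function of order at least three in variables $y$. If the corank is one and the Milnor number is at least three, this order is at least four.

A tangent vector to the component therefore vanishes at each singular point. At a degenerate point it vanishes modulo $(z')+(y)^2$, and in the last case it vanishes modulo $(z')+(y)^3$. In every case it vanishes on a subscheme of length three of the singular scheme. By the claim, this imposes three independent conditions.
\end{proof}

\subsection{A normal form for the periods}

\begin{proposition}\label{prop:normal}
Near every $b_0\in M\setminus Y$ the period map factors as $\Pi=\Psi\circ\Pi'$, where $\Pi'$ is holomorphic at $b_0$ and $\Psi$ is as follows.
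\begin{enumerate}[(i)]
\item If $X_{b_0}$ is smooth, $\Psi$ is the identity.
\item If $X_{b_0}$ has one or two nodes with vanishing cycles $\delta_i$, then $\Psi$ is the product of the $\Psi_{\delta_i}$. The periods $t_i$ form part of a coordinate system and define the branches of $D$.
\item If $X_{b_0}$ has a cusp with vanishing homology $V$, then $H_3=V\oplus V^\perp$ and $\Psi=\varpi_0\times\mathrm{id}$. The first component of $\Pi'$ is a submersion $a=(a_2,a_3)$, and $D=\{\Delta(a)=0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (ii), $t_i$ is a unit times the smoothing parameter of the $i$-th node. The functions
\[
\Pi'_\gamma=\Pi_\gamma-\sum_i\frac{\langle\delta_i,\gamma\rangle}{2\pi i}\,t_i\log t_i
\]
are single-valued and bounded, hence holomorphic.

In (iii), the form on $V$ is nondegenerate, which gives the splitting. Cycles orthogonal to the vanishing cycles can be moved away from the singular point, so their periods are holomorphic. It remains to treat $V$. We use a version of Moser's method for volume forms.

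\smallskip\noindent\textbf{Step 1: reduction to elliptic integrals.}
In suitable local coordinates the family is $z_1z_2=w^2-4v^3+s_2v+s_3$, where $s=(s_2,s_3)$ is a submersion vanishing at $b_0$. The form $\Omega_b$ is a unit times the standard residue form. The Brieskorn module is free on $dz$ and $v\,dz$. Integration over the circle in $z_1$ turns the periods of these two generators into a constant times $\varpi_0$ and $\varpi_1$. Hence
\begin{equation}\label{eq:ab}
\Pi|_V=\alpha(b)\,\varpi_0(s)+\beta(b)\,\varpi_1(s)
\end{equation}
with $\alpha,\beta$ holomorphic. The value $\alpha(b_0)$ is a nonzero multiple of the value of the unit at the cusp, so $\alpha(b_0)\neq0$.

\smallskip\noindent\textbf{Step 2: absorbing $\alpha$ and $\beta$.}
The vector fields
\[
\xi_0=\tfrac45a_2\partial_{a_2}+\tfrac65a_3\partial_{a_3},\qquad
\xi_1=\tfrac67a_3\partial_{a_2}+\tfrac1{21}a_2^2\partial_{a_3}
\]
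vanish at the origin and are tangent to $\{\Delta=0\}$. Let $I_k=\frac1{2\pi i}[v^kdv/w]$. Reduction modulo exact forms gives
\[
I_2=\tfrac1{12}a_2I_0,\qquad
\varpi_0=-\tfrac35a_3I_0-\tfrac25a_2I_1,\qquad
\varpi_1=-\tfrac1{42}a_2^2I_0-\tfrac37a_3I_1 .
\]
Since $\partial_{a_3}\varpi_j=-\frac12I_j$ and $\partial_{a_2}\varpi_j=-\frac12I_{j+1}$, we obtain
\[
\xi_0\varpi_0=\varpi_0,\qquad\xi_1\varpi_0=\varpi_1,\qquad\xi_1\varpi_1=\tfrac5{84}a_2\varpi_0 .
\]
Put $\chi_{\sigma,\rho}=\exp(\sigma\xi_0)\circ\exp(\rho\xi_1)$. These linear equations show that $\varpi_0(\chi_{\sigma,\rho}(s))$ is a combination of $\varpi_0(s)$ and $\varpi_1(s)$, with coefficients holomorphic in $(\sigma,\rho,s)$. At $s=0$ the coefficients are $(e^\sigma,e^\sigma\rho)$.

The map $(\sigma,\rho)\mapsto(e^\sigma,e^\sigma\rho)$ is a local isomorphism onto $\C^*\times\C$. By the implicit function theorem there are holomorphic functions $\sigma(b),\rho(b)$ for which the coefficients are those of \eqref{eq:ab}. Set $a(b)=\chi_{\sigma(b),\rho(b)}(s(b))$. Then $\Pi|_V=\varpi_0(a)$. The flows fix the origin and preserve $\{\Delta=0\}$, so $a$ is a submersion and $D=\{\Delta(a)=0\}$. The skew forms on $V$ and on $H_1(E_a)$ agree, since both are determined by the monodromy.
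\end{proof}

\subsection{The regularized period map is an immersion}

\begin{proposition}\label{prop:lag}
Let $b_0\in M\setminus Y$. In the LG case the periods of $K$ depend only on $\tau$, and $\Pi'$ is a Lagrangian immersion at fixed $\tau$ near $b_0$. In the CY case the orbit of $b_0$ under $SL_5$ has dimension $24$, and $\Pi'$ is a Lagrangian immersion on a transverse slice.
\end{proposition}

\begin{proof}[Proof in the LG case]
The argument follows the study of period maps by Varchenko--Givental \cite{VG}. After intersecting with a large ball, the periods are defined near $M$ in all of $\C^\mu$, and Proposition~\ref{prop:normal} holds there. Put $\eta_i=\partial\Pi/\partial u_i$ for $1\leq i\leq\mu$, restricted to $M^\circ$. It has weight $\alpha_i-2$.

By Proposition~\ref{prop:normal}(ii), the $\eta_i$ grow at most logarithmically at one-node points. A monodromy-invariant polynomial in the $\eta_i$ therefore extends to an entire function on $M$. All coordinates of $M$ have positive weight. So such a function vanishes if its weight is negative and is constant if its weight is zero. We apply this three times.

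First, the monodromy is generated by transvections, so $\det(\eta_1,\dots,\eta_\mu)$ is invariant. Its weight is $\sum(\alpha_i-2)=0$, so it is constant. At $f_b=f-1$, the class $\eta_i$ is a nonzero constant times $(\alpha_i-1)[\phi_i\,dz/df]$, and these classes form a basis. Hence the determinant is a nonzero constant.

Second, $K$ is fixed by the monodromy, so $\eta_i$ vanishes on $K$ for $i\leq r$. Thus the periods of $K$ depend only on $\tau$. The space $K$ is also the fixed space of the classical monodromy of $f$. Its dimension is therefore the number of $\alpha_i$ equal to $2$, and $H_3/K$ has dimension $2r$.

Third, for $i,j\leq r$ the symplectic pairing of $\eta_i$ and $\eta_j$ has negative weight, so it vanishes. Thus $\Pi$ is isotropic at fixed $\tau$. The same holds for $\Pi'$, since $\Psi$ is symplectic.

Finally, $\Psi$ has constant nonzero Jacobian, and so does $\Pi$ along $M^\circ$. Hence the Jacobian of $\Pi'$ on $\C^\mu$ is nonzero at $b_0$. In particular $\Pi'$ is an immersion at fixed $\tau$.
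\end{proof}

\begin{proof}[Proof in the CY case]
Write $f_0$ for $b_0$. The map $\Pi'$ is isotropic by Griffiths transversality, and it is constant along $SL_5$-orbits. A resolution of $X_{f_0}$ carries a nonzero holomorphic $3$-form, so $X_{f_0}$ is not covered by rational curves. Hence no one-parameter subgroup of $PGL_5$ preserves it. Thus $\mathfrak{gl}_5\cdot f$ has dimension $25$ for all $f$ near $f_0$.

Let $\phi$ be a quintic with $d\Pi'(\phi)=0$ at $f_0$. We must show that $\phi\in\mathfrak{sl}_5\cdot f_0$.

\smallskip\noindent\textbf{Step 1: vanishing of residues.}
The vector $\phi$ kills the $t_i$, or $a_2$ and $a_3$ in the cusp case. Extend it to a holomorphic vector field $\xi$ that kills these functions identically. The class $\nabla_\xi\Omega$ vanishes on the vanishing cycles. Its periods are holomorphic and vanish at $f_0$. So it is Poincar\'e dual to $\sum c_k(f)\gamma_k$, where the $\gamma_k$ are orthogonal to the vanishing cycles and $c_k(f_0)=0$.

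The $\gamma_k$ can be moved away from the singular points. For every form $\psi$ of degree $10$, the periods of $\Res(\psi\vartheta/f^3)$ over the $\gamma_k$ are therefore holomorphic at $f_0$. So the cup product of this class with $\nabla_\xi\Omega$ tends to zero as $f\to f_0$ in $M^\circ$.

By the formula of Carlson--Griffiths \cite{CG}, this cup product is a fixed nonzero constant times $\res_f(\xi(f)\psi)$. Here $\res_f$ is the Grothendieck residue for the partial derivatives of $f$. Hence $\res_f(\xi(f)\psi)\to0$.

\smallskip\noindent\textbf{Step 2: the Bezoutian.}
Write $\partial_if(z)-\partial_if(z')=\sum_jh_{ij}(z,z')(z_j-z_j')$ with $h_{ij}$ linear in $f$. Let $\sum_k\varphi_k(z)\psi_k(z')$ be the part of $\det(h_{ij})$ of bidegree $(5,10)$. For smooth $f$, the Bezoutian inverts the residue pairing \cite{SS}. This gives
\[
\xi(f)-\sum_k\res_f\big(\xi(f)\psi_k\big)\varphi_k\ \in\ \mathfrak{gl}_5\cdot f .
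\]
The subspaces on the right have constant dimension near $f_0$. Letting $f\to f_0$ gives $\phi\in\mathfrak{gl}_5\cdot f_0$.

\smallskip\noindent\textbf{Step 3: the scalar direction.}
It remains to show that $d\Pi'(f_0)\neq0$. Suppose otherwise. By homogeneity, all periods of cycles orthogonal to the vanishing cycles then vanish at $f_0$. The periods of the vanishing cycles vanish there too, and all periods are bounded. Together these two sets of cycles span a space that contains a real Lagrangian subspace. The bilinear relations therefore give $\int_{X_f}\Omega\wedge\bar\Omega\to0$. This is impossible, because a neighborhood of a smooth point of $X_{f_0}$ contributes a fixed positive amount to the absolute value of this integral.
\end{proof}

\section{Proof of Theorems~\ref{thm:LG} and~\ref{thm:CY}}\label{sec:proof}

\subsection{Local solutions}

In this subsection, in the CY case, we work on a slice and extend all functions constantly along the orbits.

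\begin{lemma}\label{lem:gap}
Adapted frames exist at every one-node point $b$. A state $Z$ has the gap at $b$ if and only if $Z=\cG_\delta Z'$, where $Z'$ is a state on $\Pi'$ that is holomorphic at $b$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:lag}, the linear functions that vanish on the tangent space of $\Pi'$ form a Lagrangian subspace. It does not contain $t$, because $dt\neq0$ at fixed $\tau$. In the LG case this holds since $\partial t/\partial u_1\neq0$. So $t$ lies in a complementary Lagrangian subspace, and this gives an adapted frame.

In any adapted frame we have $Z'=Z/G(t)$. A state on $\Pi'$ is holomorphic at $b$ in one admissible coordinate system if and only if it is so in all of them.
\end{proof}

In an adapted frame $dx/\vol$ is a unit, and $\Disc$ is a unit times $t$. So the function $F_1$ of \eqref{eq:F1} has the gap.

\begin{proposition}\label{prop:local}
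Let $g\geq2$, and let $Z$ satisfy {\rm(A1)} and {\rm(A2)} up to genus $g-1$. Every $b_0\in M\setminus Y$ has a neighborhood on which $Z$ extends to genus $g$ with the same properties.
\end{proposition}

\begin{proof}
Let $U$ be a small ball around $b_0$, on which some Darboux coordinates are admissible for $\Pi'$. Let $\cU$ be the following kernel for the map $\Psi$ of Proposition~\ref{prop:normal}:
\[
\cU=\mathrm{id},\qquad\cG_\delta,\qquad\cG_{\delta_1}\cG_{\delta_2},\qquad\text{or}\qquad\cK\otimes1,
\]
according as $X_{b_0}$ is smooth or has one node, two nodes or a cusp.

\smallskip\noindent\textbf{Step 1: holomorphic states give solutions.}
Let $Z'$ be a holomorphic state on $\Pi'$ over $U$. Since $\cU$ is compatible with monodromy, $\cU Z'$ is a state over $U\setminus D$. We check the gap at a one-node point $b\in U$ by Lemma~\ref{lem:gap}.

For one node there is nothing to check. For two nodes, suppose that $t_1(b)=0$ and $t_2(b)\neq0$. Then $\cU Z'=\cG_{\delta_1}(\cG_{\delta_2}Z')$, and the inner state is holomorphic at $b$. The other branch is treated in the same way, since the two kernels commute. For a cusp, \eqref{eq:factor} gives
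\[
\cU Z'=\cG_\delta\big((\cK'\otimes1)Z'\big),
\]
and again the inner state is holomorphic at $b$.

\smallskip\noindent\textbf{Step 2: matching the lower genera.}
Start with any holomorphic state $Z'$. Then $\cU Z'$ and $Z$ agree in genus zero. Suppose that they agree below genus $k$, where $1\leq k\leq g-1$.

Their difference in genus $k$ is a function $h$ on $U\setminus D$ that does not depend on the frame. Both states have the gap, so $h$ is holomorphic at the one-node points. The remaining points of $D$ have codimension at least two. Hence $h$ is holomorphic on $U$ by Hartogs' theorem. For $k=1$ the difference is defined only up to constants, so we apply this argument to $dh$ and integrate over the ball.

Add $h$ to the genus $k$ term of $Z'$. By Lemma~\ref{lem:kernel}, the two states now agree below genus $k+1$. After finitely many steps $\cU Z'$ agrees with $Z$ up to genus $g-1$. Its genus $g$ term is the required extension.
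\end{proof}

\subsection{Global solutions}

\begin{proof}[Proof of Theorems~\ref{thm:LG} and~\ref{thm:CY}]
Let $g\geq2$ and suppose that (A1)--(A3) hold up to genus $g-1$. The induction starts from \eqref{eq:F1}.

\smallskip\noindent\textbf{Step 1: a torsor.}
For $U\subset M\setminus Y$ open, let $\mathcal S(U)$ be the set of genus $g$ terms over $U\cap M^\circ$ that satisfy (A1) and (A2). In the CY case we allow them, for now, to vary along the $SL_5$-orbits. This makes sense because $F_g$ enters the genus $g$ part of (A1) without derivatives.

Adding a holomorphic function on $U$ preserves $\mathcal S(U)$. Conversely, two elements of $\mathcal S(U)$ differ by a function that is holomorphic on $U\cap M^\circ$ and at the one-node points, hence on $U$. By Proposition~\ref{prop:local}, the sheaf $\mathcal S$ has sections near every point. So it is a torsor under $\cO_{M\setminus Y}$.

\smallskip\noindent\textbf{Step 2: triviality.}
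Scheja's theorem \cite{Sch} states that removing an analytic subset of codimension at least three from a complex manifold changes neither $H^0(\cO)$ nor $H^1(\cO)$. By Lemma~\ref{lem:codim},
\[
H^1(M\setminus Y,\cO)=H^1(M,\cO)=0 .
\]
Hence $\mathcal S$ has a global section $s$, and its global sections form an affine space over $\cO(M)$.

\smallskip\noindent\textbf{Step 3: averaging.}
Clearing the denominators of the weights gives an action of the circle on the family. If an element multiplies the periods by $\lambda$, let it act on $F_g$ by pullback followed by multiplication by $\lambda^{2g-2}$. Conditions (A1) and (A2) are invariant under $(x,p,\hbar)\mapsto(\lambda x,\lambda p,\lambda^2\hbar)$, and the lower genera are homogeneous. So the circle acts on $\mathcal S$.

Let $\Gamma$ be this circle in the LG case, and its product with $SU(5)$ in the CY case. The map $k\mapsto k\cdot s-s$ from $\Gamma$ to $\cO(M)$ is continuous. So
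\[
s+\int_\Gamma(k\cdot s-s)\,dk
\]
is a $\Gamma$-invariant section. Invariance under the circle is (A3). In the CY case the section is killed by $\mathfrak{su}(5)$, hence by $\mathfrak{sl}_5$. It is therefore a function of $x$ in every admissible frame. This proves that the extension to genus $g$ exists.

\smallskip\noindent\textbf{Step 4: the ambiguity.}
The extensions form an affine space over the entire functions on $M$ of weight $(2-2g)\theta$, which in the CY case must also be $SL_5$-invariant.

In the LG case this weight is negative, while all coordinates have positive weight. So the extension is unique, and Theorem~\ref{thm:LG} follows by induction on $g$.

In the CY case these functions are the invariant polynomials of degree $2g-2$. A nonzero invariant of degree $k\geq1$ requires a Young diagram with five rows in $(\mathrm{Sym}^5\C^5)^{\otimes k}$. By Pieri's rule this forces $k\geq5$. So there is no ambiguity for $g=2,3$, and Theorem~\ref{thm:CY} follows.
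\end{proof}

\appendix

\section{The gap for the Weierstrass curve}\label{app}

The gap in Proposition~\ref{prop:W} is proved in \cite{IILZ}. For the reader's convenience we derive it from the general properties of the recursion in \cite{EO}.

Let two roots of $4v^3-a_2v-a_3$ collide at fixed $a_2\neq0$, so that $t\to0$. Normalize the bidifferential $\omega_{0,2}$ on the vanishing cycle $\delta$. Choose a fixed disc in the $v$-plane that contains the two colliding roots and not the third. The part of $E_a$ over this disc is an annulus.

Let $z_0$ lie outside the annulus, and write $z\mapsto\bar z$ for the hyperelliptic involution. The form $\omega_{0,2}(z_0,\cdot)$ has zero period on $\delta$, and it stays bounded near the two boundary circles as $t\to0$. Its Laurent expansion shows that $\int_{\bar z}^z\omega_{0,2}(z_0,\cdot)$ is single-valued on the annulus and stays bounded there.

The form $w\,dv$ vanishes only at the branch points. The sum of the residues of the recursion at the two colliding branch points is therefore an integral over the boundary of the annulus. By induction on $2g-2+n$, every $\omega_{g,n}$ stays bounded away from the node as $t\to0$, apart from its usual poles at the third branch point.

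The variation formula of \cite{EO} expresses $\partial F_g/\partial a_2$, at fixed $t$, as a residue at infinity involving $\omega_{g,1}$. So this derivative is bounded. The function $F_g$ is single-valued around $t=0$, and hence its polar part does not depend on $a_2$. By homogeneity, the polar part is a constant times $t^{2-2g}$.

By the singular limit theorem of \cite{EO}, the constant is the free energy of the Weber curve with unit period. This equals $\mathrm B_{2g}/(2g(2g-2))$; see \cite{IKT}.

\end{document}
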